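\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Global and local rigidity of the stable norm of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a metric on $T^n$ is flat if its stable norms on $H_1$ and on $H_d$, for one $d$ with $n/2<d<n$, are those of a flat metric. Neither equality of volumes nor closeness to the flat metric is assumed.

Near a flat metric, regularity of a single stable norm already forces flatness: differentiability suffices on $H_1$, and a $C^{1,\alpha}$ bound with $\alpha>1/3$ suffices on $H_d$ for $d\leq n-2$. We also obtain a stability estimate with any H\"older exponent less than one.
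\end{abstract}
\maketitle

\section{Introduction}

The stable norm $\|\cdot\|_{s,g}$ of a metric $g$ on $T^n=\R^n/\Z^n$ assigns to a class in $H_d(T^n,\R)$ the least mass of a real cycle representing it. It is determined by the marked $d$-area spectrum, which for $d=1$ is the marked length spectrum. A long-standing problem is whether these data recognize flat metrics.

On $T^2$ they do, and Bangert \cite{Ba} showed that differentiability of the stable norm is enough. In higher dimensions the known rigidity theorems use the volume or are local. By Burago--Ivanov \cite{BI}, a metric with the volume and the stable norm on $H_1$ of a flat metric is flat. Osuna \cite{Os} considered $H_1$ and $H_{n-1}$ together, but his argument also uses equality of volumes, as observed in \cite{MNS}.

Marques--Neves--Sun \cite{MNS} proved that a metric \emph{close} to a flat metric $g_0$ is isometric to it if the two stable norms agree on $d$-dimensional subtori, where either $d\leq n-2$, or $d=n-1$ and the volumes are equal. They, and independently Nguyen \cite{Ng}, found non-flat metrics on $T^3$ with Euclidean stable norm on $H_2$. Nguyen also removed the closeness assumption in the case of $H_2(T^3)$ and equal volumes, for the cubic flat norm and metrics with a free isometric circle action.

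Our first theorem has no assumption of closeness, volume or symmetry. Throughout, $g_0$ is a metric with constant coefficients. If a $d$-plane $P\subset\R^n$ is rational, that is, spanned by integer vectors, then $T_P$ denotes the corresponding subtorus and ${\bf M}(T_P)$ its $g_0$-area.

\begin{thm}\label{global}
Let $n/2<d\leq n-1$ and let $g$ be any smooth metric on $T^n$. Suppose that
\begin{itemize}
\item[(i)] $\|v\|_{s,g}\geq\|v\|_{s,g_0}$ for every $v\in H_1(T^n,\R)$;
\item[(ii)] $\|T_P\|_{s,g}\leq{\bf M}(T_P)$ for every rational $d$-plane $P$.
\end{itemize}
Then $g$ is isometric to $g_0$ by a diffeomorphism homotopic to the identity.
\end{thm}

The case $d=n-1$ removes the volume hypothesis from Osuna's theorem; this case was pointed out as unknown in \cite[Section 1]{MNS}. The examples on $T^3$ show that (i) cannot be omitted. For $2\leq d\leq n/2$ the conclusion holds if one additional subtorus is controlled (Theorem \ref{global.general}).

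\begin{cor}
Let $n\geq3$ and $n/2<d\leq n-1$. Among all smooth metrics on $T^n$, a flat metric is determined up to isometry by its marked length spectrum and its marked $d$-area spectrum. In particular, it is determined by its stable norm on $H_*(T^n,\R)$.
\end{cor}

We turn to results which use only one degree. In \cite[Theorem 1.1]{MNS} the stable norm is required to be exactly Euclidean on subtori. We show that its values need not be prescribed. For $d=1$ we obtain the local version of Bangert's theorem in every dimension.

\begin{thm}\label{differentiable}
Let $n\geq3$. There is a neighborhood $\mathcal U$ of $g_0$ in the smooth topology such that $g\in\mathcal U$ is flat if and only if its stable norm on $H_1(T^n,\R)$ is differentiable away from the origin.
\end{thm}

Differentiability of this norm was studied by Burago--Ivanov--Kleiner \cite{BIK}, and its relation with integrability on surfaces by Massart--Sorrentino \cite{MS}. The analogous statement for $H_{n-1}$ is false by the examples of \cite{MNS,Ng}.

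In intermediate degrees even a flat metric has a non-differentiable stable norm, so we restrict the norm to the simple vectors in $H_d(T^n,\R)=\Lambda^d\R^n$.

\begin{thm}\label{holder}
Let $1\leq d\leq n-2$, $1/3<\alpha\leq1$ and $\Lambda>0$. There is a neighborhood $\mathcal U$ of $g_0$ in the smooth topology with the following property. If $g\in\mathcal U$ satisfies
\begin{equation}\label{second.difference}
\|\tau+\tau'\|_{s,g}+\|\tau-\tau'\|_{s,g}-2\|\tau\|_{s,g}\leq\Lambda|\tau'|_{g_0}^{1+\alpha}
\end{equation}
whenever $\tau$ and $\tau\pm\tau'$ are simple $d$-vectors with $|\tau|_{g_0}=1$, then $g$ is flat.
\end{thm}

The hypothesis of \cite[Theorem 1.1]{MNS} implies \eqref{second.difference} with $\alpha=\Lambda=1$. Our method also makes that theorem quantitative. Set
$$\Delta_d(g)=\sup_{P\text{ rational $d$-plane}}\left|\frac{\|T_P\|_{s,g}}{{\bf M}(T_P)}-1\right|.$$

\begin{thm}\label{stability}
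Let $1\leq d\leq n-2$ and $0<\beta<1$. There are $C>0$ and a neighborhood $\mathcal U$ of $g_0$ in the smooth topology such that for every $g\in\mathcal U$ some diffeomorphism $\varphi$ satisfies
$$|\varphi^*g-g_0|_{C^0}\leq C\Delta_d(g)^\beta.$$
\end{thm}

Constant multiples of $g_0$ show that no exponent $\beta>1$ is possible.

The strongest statement one could hope for is global rigidity from a single degree, with equal volumes when $d=n-1$. We do not prove this. Theorem \ref{global} is global but uses two degrees, and the other three theorems use one degree but are local. In particular, the two questions on $H_{n-1}$ raised in \cite[Section 1.2]{Ng} are not answered here.

\subsection{Remarks about the proofs}
Theorem \ref{global} starts from the classical idea, due to Besicovitch and Gromov \cite{Gr}, of bounding areas below by wedging differentials of $1$-Lipschitz functions. In the case of equality we obtain an isometric copy of every $d$-plane in the universal cover. In higher codimension these copies could a priori occupy a very thin set, and this is the main difficulty. We use intersections and an ergodic theorem of Pugh--Shub \cite{PS} to make almost all of them pass through one point.

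For the local theorems we use the divergence-free gauge of \cite{MNS} and a variant of their selection of a plane with controlled small divisors. Their plane avoids all resonances, whereas ours is resonant with the largest Fourier mode of the metric. The problem then becomes a perturbed pendulum, and the flat piece of the pendulum's effective Hamiltonian \cite{LPV} yields an approximate corner of the stable norm. When $d=1$ we turn it into an exact corner by gluing Lipschitz functions.

\section{Notation}

We identify tensors on $T^n$ with periodic tensors on $\R^n$, the space $H_d(T^n,\R)$ with $\Lambda^d\R^n$, and $H^d(T^n,\R)$ with the constant $d$-forms. The symbols $p\cdot q$ and $|p|$ refer to a background constant metric, which is $g_0$ until Section \ref{corner.section}. For an oriented plane $P$ we write $\vec P$ for its unit simple vector and $\Omega_P=\vec P\cdot(\,\cdot\,)$ for the dual form. If $P$ is rational then $[T_P]={\bf M}(T_P)\vec P$. Rational planes are dense, so an inequality for the norms of all $T_P$ extends by continuity to all $\vec P$.

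We use two facts from \cite{Fe}. First, $\|w\|_{s,g}$ is the minimum of the $g$-masses of closed normal currents in the class $w$. Second, the dual norm of a cohomology class is the infimum of the comasses of the closed forms in it.

A function $u$ on $\R^n$ has \emph{slope} $a\in\R^n$ if $u(x)-a\cdot x$ is periodic. By the Arzel\`a--Ascoli theorem and mollification, $a\in H^1(T^n,\R)$ has dual norm at most $1$ exactly when there is a Lipschitz function $u$ of slope $a$ with $|du|_g\leq1$ almost everywhere.

\section{Proof of Theorem \ref{global}}

Theorem \ref{global} is the case $k=d$ of the following result.

\begin{thm}\label{global.general}
Let $2\leq d,k\leq n-1$ with $d+k>n$. Suppose that $\|v\|_{s,g}\geq|v|$ on $H_1(T^n,\R)$, that $\|\vec P'\|_{s,g}\leq1$ for every $d$-plane $P'$, and that $\|\vec P\|_{s,g}\leq1$ for one $k$-plane $P$. Then $g$ is isometric to $g_0$ by a diffeomorphism homotopic to the identity.
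\end{thm}

\subsection{Basic idea}
Each of the planes in the statement acts on the support of a minimizing current, and the orbits are isometric copies of that plane. A $P$-orbit and a $P'$-orbit must meet, and then they share a line in each direction $v\in P\cap P'$. For generic $v$ this line is dense in a fixed compact set $K_0$. Hence all of $K_0$ is covered by $P'$-orbits, for almost every $P'$. The orbits through one point of $K_0$ assemble into an isometry of $\R^n$.

\subsection{Preliminaries}
By the first hypothesis and duality, for every $p\in\R^n$ there is a Lipschitz function $w_p$ of slope $p$ with
\begin{equation}\label{subsolution}
|dw_p|_g\leq|p|.
\end{equation}
Bernard \cite{Be}, refining Fathi--Siconolfi \cite{FS}, proved that if $H$ is a Tonelli Hamiltonian on a closed manifold and $H(x,du)\leq c$ has a Lipschitz solution, then it has a $C^{1,1}$ solution. Applying this to $H(x,\eta)=\frac12|p+\eta|_g^2$, we may take $w_p\in C^{1,1}$. We fix these functions once and for all and set $E_p=\nabla^gw_p$. This is a Lipschitz vector field on $T^n$.

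\begin{prop}\label{flats}
Let $P$ be a $k$-plane with $k\geq2$ and $\|\vec P\|_{s,g}\leq1$. There are a nonempty closed $\Z^n$-invariant set $K_P\subset\R^n$ and a continuous action $\Phi$ of $P$ on $K_P$, commuting with $\Z^n$, such that for all $x\in K_P$ and $p,q\in P$:
\begin{itemize}
\item[(a)] $t\mapsto\Phi_{tp}x$ is the integral curve of $E_p$ through $x$;
\item[(b)] $w_q(\Phi_px)=w_q(x)+p\cdot q$ and $\dist_g(\Phi_px,\Phi_qx)=|p-q|$;
\item[(c)] $|\Phi_px-x-p|\leq C(1+|p|)^{1/2}$, where $C=C(g,g_0)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $p_1,\dots,p_k$ be an oriented orthonormal basis of $P$, and write $w_i=w_{p_i}$ and $E_i=E_{p_i}$. Let $S=\vec S\mu$ be a closed current in the class $\vec P$, with mass measure $\mu$ and $\mu(T^n)\leq1$. Let $K_P$ be the preimage in $\R^n$ of the support of $\mu$.

\smallskip
\emph{Step 1: $E_p$ is linear and isometric in $p\in P$ on $K_P$.}
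If $f_1,\dots,f_k$ are $C^1$ functions with slopes $a_1,\dots,a_k$, then smooth approximation gives
\begin{equation}\label{periods}
S(df_1\wedge\dots\wedge df_k)=\det(a_i\cdot p_j).
\end{equation}
The $g$-Euclidean norm of $\vec S$ is at most its mass norm, which is $1$. Therefore
$$1=S(dw_1\wedge\dots\wedge dw_k)\leq\int|E_1\wedge\dots\wedge E_k|_g\,d\mu\leq1.$$
Equality holds throughout. Thus $\mu$ is a probability measure, $\vec S=E_1\wedge\dots\wedge E_k$ almost everywhere, and, by continuity, $E_1,\dots,E_k$ are $g$-orthonormal at every point of $K_P$.

Fix $i\neq j$ and take $f_l=w_l$ in \eqref{periods} for $l\neq i,j$. For $C^1$ functions $f,f'$ with slopes $a,a'$ we obtain
\begin{equation}\label{two.functions}
\int(E_if\,E_jf'-E_jf\,E_if')\,d\mu=(a\cdot p_i)(a'\cdot p_j)-(a\cdot p_j)(a'\cdot p_i).
\end{equation}
The choice $f'=w_j$ gives
\begin{equation}\label{one.function}
\int E_if\,d\mu=a\cdot p_i.
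\end{equation}
For $p\in P$, apply this with $f=w_p$ and use \eqref{subsolution} to get
$$\int\Big|E_p-\sum_i(p\cdot p_i)E_i\Big|_g^2d\mu\leq|p|^2-2|p|^2+|p|^2=0.$$
Hence $E_p=\sum_i(p\cdot p_i)E_i$ on $K_P$.

\smallskip
\emph{Step 2: the frame is parallel.}
By Step 1 and \eqref{one.function}, $\int E_pf\,d\mu=0$ for all periodic $C^1$ functions $f$ and all $p\in P$. Since $E_p$ is Lipschitz, uniqueness for the continuity equation shows that its flow preserves $\mu$, and hence $K_P$. A flow line in $K_P$ has speed $|p|$, and the $|p|$-Lipschitz function $w_p$ increases along it at rate $|p|^2$. So it is a minimizing geodesic.

For a Lipschitz function $F$ on $T^n$, let $D_pF$ be its derivative along the flow of $E_p$. By invariance and Fubini's theorem it exists $\mu$-almost everywhere, and
$$\int f\,D_pF\,d\mu=-\int F\,E_pf\,d\mu\quad\text{for all }f\in C^1(T^n).$$
In particular, $D_p$ is linear in $p\in P$. We apply it to vector fields componentwise, in the standard coordinates.

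Taking $f$ periodic and $f'$ a coordinate function in \eqref{two.functions} gives $D_{p_i}E_j=D_{p_j}E_i$. So $D_pE_q$ is symmetric and bilinear in $p,q\in P$. The geodesic equation reads $D_pE_p+\Gamma(E_p,E_p)=0$, where $\Gamma$ denotes the Christoffel symbols of $g$. Polarizing,
$$D_pE_q+\Gamma(E_p,E_q)=0\quad\mu\text{-almost everywhere}.$$
Thus $E_q$ is parallel along the flow line of $E_p$ through $\mu$-almost every point. By continuity this holds for every point of $K_P$.

\smallskip
\emph{Step 3: the flows commute.}
Consider the bundle of $g$-orthonormal $k$-frames $(x,e_1,\dots,e_k)$ over $\R^n$. Let $B_i$ be the smooth vector field whose flow $\Psi^i$ transports a frame in parallel along the geodesic with initial velocity $e_i$. The bracket $[B_i,B_j]$ is vertical because the connection is torsion free. By Step 2 the Lipschitz graph
$$\hat K=\{(x,E_1(x),\dots,E_k(x)):x\in K_P\}$$
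is invariant under each $\Psi^i$.

In coordinates, $\Psi^j_{-s}\Psi^i_{-s}\Psi^j_s\Psi^i_s$ moves $\hat x\in\hat K$ by $s^2[B_i,B_j](\hat x)+O(s^3)$. It therefore moves the base point by $O(s^3)$. Since $\hat K$ is a Lipschitz graph, it moves $\hat x$ itself by $O(s^3)$, and so $[B_i,B_j]=0$ on $\hat K$. As $\hat K$ is invariant, $(\Psi^i_t)_*B_j=B_j$ at all of its points. Hence the flows commute on $\hat K$.

Projecting to $K_P$ gives an action $\Phi$ of $P$, for which the differential of $p\mapsto\Phi_px$ is $q\mapsto E_q(\Phi_px)$. This proves (a). By Step 1 it also gives the first identity in (b) and the inequality $\dist_g(\Phi_px,\Phi_qx)\leq|p-q|$. The reverse inequality follows by applying the first identity and \eqref{subsolution} to $w_{p-q}$.

\smallskip
\emph{Step 4: proof of (c).}
For unit $q\in\R^n$ the periodic functions $w_q(x)-q\cdot x$ are uniformly Lipschitz, so their oscillation is at most a constant $C$. Let $y=\Phi_px$ with $p\neq0$. Taking $q$ in the direction of $y-x$ gives $|y-x|\leq|p|+C$. Taking $q=p/|p|$ and using (b) gives $p\cdot(y-x)\geq|p|^2-C|p|$. Therefore $|y-x-p|^2\leq4C|p|+C^2$.
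\end{proof}

We will use the following theorem of Pugh--Shub \cite{PS}: if $\R^k$ acts continuously on a compact metric space and $\nu$ is an ergodic invariant probability measure, then every element of $\R^k$ outside a countable union of hyperplanes is itself ergodic for $\nu$.

\subsection{Proof of Theorem \ref{global.general}}
Apply Proposition \ref{flats} to the $k$-plane $P$. Choose an ergodic invariant probability measure for the action on $K_P/\Z^n$, and let $K_0\subset K_P$ be the preimage of its support. Call $v\in P\setminus\{0\}$ \emph{good} if the flow $\Phi_{tv}$ has a dense orbit in $K_0/\Z^n$. By the Pugh--Shub theorem, almost every direction in $P$ is good.

Call a $d$-plane $P'$ \emph{admissible} if $P+P'=\R^n$ and $P\cap P'$ contains a good vector. For a uniformly distributed $P'$, almost surely $P+P'=\R^n$ and $\dim(P\cap P')=k+d-n\geq1$. The distribution of $P\cap P'$ is invariant under the orthogonal group of $P$. Hence almost every $P'$ is admissible.

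\begin{lemm}\label{inclusion}
If $P'$ is admissible, then $K_0\subset K_{P'}$.
\end{lemm}

\begin{proof}
Let $\Phi'$ be the action on $K_{P'}$ and pick $x'\in K_{P'}$. Let $v\in P\cap P'$ be good, and choose $x\in K_0$ whose orbit under $\Phi_{tv}$ is dense modulo $\Z^n$. Let $R\subset P'$ be a linear complement of $P\cap P'$. By (c), the continuous map
$$P\times R\to\R^n,\qquad(p,p')\mapsto\Phi_px-\Phi'_{p'}x',$$
differs from the isomorphism $(p,p')\mapsto p-p'$ by a term of sublinear growth. By degree theory it has a zero. So there is a point $y=\Phi_px$ which belongs to $K_{P'}$.

By (a) and uniqueness of the integral curves of $E_v$, we have $\Phi_{tv}y=\Phi'_{tv}y\in K_{P'}$ for all $t$. On the other hand, $\Phi_{tv}y=\Phi_p(\Phi_{tv}x)$ and $\Phi_p$ is a homeomorphism of $K_0/\Z^n$. So this orbit is dense in $K_0/\Z^n$. Since $K_{P'}$ is closed and $\Z^n$-invariant, it contains $K_0$.
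\end{proof}

There is a dense sequence $D\subset\R^n$ any $d$ members of which span an admissible plane; a sequence of independent Gaussian vectors has this property almost surely. Fix $o\in K_0$. For $p\in D$, let $\iota(p)$ be the image of $o$ under the time-one flow of $E_p$.

Since $d\geq2$, any $p,q\in D$ lie in a common admissible plane $P'$, and $o\in K_{P'}$ by Lemma \ref{inclusion}. Proposition \ref{flats} then gives
\begin{equation}\label{iota}
\dist_g(\iota(p),\iota(q))=|p-q|,\qquad w_q(\iota(p))=w_q(o)+p\cdot q.
\end{equation}
Thus $\iota$ extends to a distance-preserving map $(\R^n,g_0)\to(\R^n,g)$. Its image is closed by completeness and open by invariance of domain. So $\iota$ is onto, and it is a smooth isometry by the Myers--Steenrod theorem.

By \eqref{iota}, $W=\iota^{-1}$ satisfies $q\cdot W=w_q-w_q(o)$ for all $q\in D$. Since $w_q$ has slope $q$, we get $W(x+\ell)=W(x)+\ell$ for every $\ell\in\Z^n$. Hence $W$ descends to an isometry $(T^n,g)\to(T^n,g_0)$ homotopic to the identity. \qed

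\section{Proofs of Theorems \ref{holder} and \ref{stability}}\label{corner.section}

\subsection{Basic idea}
Suppose that the largest Fourier coefficient of the metric has size $\kappa$ and frequency $\xi$, and take a generic $d$-plane $P$ inside $\ker\xi$. Up to a divergence and a quadratic error, the area density of $P$ depends only on $\xi(x)$, and it oscillates by about $\kappa$. A cycle in the class $\vec P$ can stay where this density is smallest. A cycle tilted out of $\ker\xi$ by an angle $\varepsilon$ must cross the region where it is large, at a cost of about $\varepsilon\sqrt\kappa$. This corner is much larger than the error, which is about $\kappa^2$.

\subsection{Preliminaries}\label{setup}
Let $1\leq d\leq n-2$. Fix $0<\eta\leq1/(12n)$ and an integer $r\geq n+2/\eta$. Positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $n,g_0,\eta,r$.

By the slice theorem \cite{Eb}, if $\mathcal U$ is small enough, every $g\in\mathcal U$ has a pullback $\varphi^*g$, with $\varphi$ isotopic to the identity, such that $\varphi^*g-g_0$ is $g_0$-divergence-free and as small in $C^r$ as we wish. This pullback has the same stable norm as $g$, and we replace $g$ by it. Write
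$$g=g_1+h,\qquad h=\sum_{\zeta\in\Z^n\setminus\{0\}}\widehat h(\zeta)e^{2\pi i\zeta(x)},$$
where $g_1$ is constant. We may assume $\frac12g_0\leq g_1\leq2g_0$ and $|h|_{C^r}\leq1$. From now on the background metric is $g_1$, and we use it to identify vectors with covectors.

The divergence condition says that $\widehat h(\zeta)$ annihilates the $g_0$-normal of $\ker\zeta$. Therefore
\begin{equation}\label{restriction}
|\widehat h(\zeta)|\leq C\,\big|\widehat h(\zeta)|_{\ker\zeta}\big|.
\end{equation}

If $h=0$ then $g$ is flat. Assume that $h\neq0$ and set
$$\kappa=\max_\zeta|\widehat h(\zeta)|,\qquad L=\kappa^{-\eta},\qquad\sigma=L^{2n+2}\kappa.$$
Shrinking $\mathcal U$ makes $\kappa$ and $\sigma$ as small as needed. Since $|\widehat h(\zeta)|\leq C|\zeta|^{-r}$,
\begin{equation}\label{tail}
\sum_{|\zeta|>L}|\widehat h(\zeta)|\leq CL^{n-r}\leq C\kappa^2,\qquad|h|_{C^0}\leq CL^n\kappa.
\end{equation}
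In particular, the maximum $\kappa$ is attained at some $\xi$ with $|\xi|\leq L$. Write $\xi$ as a positive multiple of a primitive covector $\xi_0$, and set $H=\ker\xi$ and $z=\xi_0(x)$.

The next lemma adapts \cite[Lemma 3.5]{MNS} to planes contained in $H$. We write $\zeta^\top$ for the orthogonal projection of $\zeta$ on $P$, and $\tr_P$ for the trace of the restriction to $P$.

\begin{lemm}\label{plane}
There is a $d$-plane $P\subset H$ such that $|\tr_P\widehat h(\xi)|\geq c\kappa$ and
$$|\zeta^\top|\geq cL^{-n-1}\quad\text{for all }\zeta\in\Z^n\setminus\Z\xi_0\text{ with }|\zeta|\leq L.$$
\end{lemm}

\begin{proof}
Choose $P\subset H$ uniformly at random. Since $1\leq d<\dim H$, a complex symmetric tensor $A$ on $H$ vanishes if $\tr_PA=0$ for all $P$. Hence the mean of $|\tr_PA|^2$ is at least $c|A|^2$. As $|\tr_PA|\leq\sqrt d\,|A|$, it follows from \eqref{restriction} that $|\tr_P\widehat h(\xi)|\geq c\kappa$ with probability at least some $c_0>0$.

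For $\zeta$ as in the statement, the projection $\zeta_H$ on $H$ has length $|\zeta\wedge\xi|/|\xi|\geq c/L$. The probability that $|\zeta^\top|\leq t|\zeta_H|$ is at most $Ct$, because $P$ contains a uniformly distributed unit vector of $H$. There are at most $CL^n$ such $\zeta$. Take $t=c'L^{-n}$, with $c'$ so small that these events have total probability less than $c_0$.
\end{proof}

Fix such a plane $P$. Summing only over $0<|\zeta|\leq L$, define
$$V=\frac12\sum_{\zeta\in\Z\xi_0}\tr_P\widehat h(\zeta)\,e^{2\pi i\zeta(x)},\qquad
b=\sum_{\zeta\notin\Z\xi_0}\frac{\tr_P\widehat h(\zeta)}{4\pi i|\zeta^\top|^2}\,e^{2\pi i\zeta(x)}\,\zeta^\top.$$
Then $V=V(z)$ is a real non-constant trigonometric polynomial of degree at most $CL$, and $b$ is a real periodic vector field tangent to $P$. By Lemma \ref{plane} and \eqref{tail},
\begin{equation}\label{decomposition}
\tfrac12\tr_Ph=V+\dv b+O(\sigma^2),\qquad|h|+|V|+|\nabla b|\leq C\sigma.
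\end{equation}
Set
$$m=1+\min V,\qquad U=V-\min V,\qquad A=\int_0^1\sqrt{U(z)}\,dz.$$
The integral of $U\geq0$ dominates each of its Fourier coefficients, so $\int_0^1U\geq c\kappa$. Since $U\leq C\sigma$,
\begin{equation}\label{A.bound}
A\geq c\kappa\sigma^{-1/2}=c\kappa^{1/2}L^{-n-1}.
\end{equation}

Let $p_1,\dots,p_d$ be an oriented orthonormal basis of $P$ and let $e=\xi_0/|\xi_0|$. Let $Q$ be the plane with $\vec Q=e\wedge p_2\wedge\dots\wedge p_d$. For $3/4\leq\lambda\leq2$ consider the closed form
$$\Omega^\lambda=\lambda\Omega_P+d(\iota_b\Omega_P).$$

\begin{lemm}\label{calibration}
There is $\delta=C\sigma^2$ such that for every unit simple $d$-vector $\tau$, with $\theta=|\tau-\vec P|$, we have at every point
\begin{equation}\label{two.sided}
-\delta+\tfrac14\theta^2\leq|\tau|_g-\Omega^\lambda(\tau)-(U+m-\lambda)\leq\delta+2\theta^2.
\end{equation}
Consequently, $\Omega^\lambda+s\,\Omega_Q$ has $g$-comass at most $1$ wherever $s^2\leq U+m-\lambda-\delta$.
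\end{lemm}

\begin{proof}
Expanding the area element and using \eqref{decomposition},
$$|\tau|_g=1+\tfrac12\tr_\tau h+O(\sigma^2)=1+V+\dv b+O(\sigma\theta+\sigma^2).$$
The form $d(\iota_b\Omega_P)$ is the Lie derivative of $\Omega_P$ along $b$. It has size $O(\sigma)$, and its value on $\vec P$ is $\dv b$ because $b$ is tangent to $P$. Since $\Omega_P(\tau)=1-\theta^2/2$,
$$\Omega^\lambda(\tau)=\lambda-\tfrac\lambda2\theta^2+\dv b+O(\sigma\theta).$$
Subtracting, and bounding $O(\sigma\theta)$ by $\theta^2/8+C\sigma^2$, gives \eqref{two.sided}. Finally, $\Omega_Q(\vec P)=0$, so $|s\,\Omega_Q(\tau)|\leq|s|\theta\leq s^2+\theta^2/4$.
\end{proof}

\begin{prop}\label{corner}
We have $\|\vec P\|_{s,g}\leq m+\delta$ and, for all $\varepsilon>0$,
\begin{equation}\label{approximate.corner}
\|\vec P+\varepsilon\vec Q\|_{s,g}+\|\vec P-\varepsilon\vec Q\|_{s,g}-2\|\vec P\|_{s,g}\geq2\varepsilon A-4\delta.
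\end{equation}
\end{prop}

\begin{proof}
Choose $z_0$ with $U(z_0)=0$, and let $\mu_0$ be the translation-invariant probability measure on the subtorus $\{z=z_0\}$. Since $P\subset H$, the current $\vec P\mu_0$ is closed and represents $\vec P$. By \eqref{two.sided} with $\lambda=m$ and $\theta=0$, its mass is at most $\int\Omega^m(\vec P)\,d\mu_0+\delta=m+\delta$.

The form $\Omega_Q$ has $dz$ as a factor. So the continuous forms $\Omega^{m-\delta}\pm\sqrt{U(z)}\,\Omega_Q$ are uniform limits of smooth closed forms. They represent $(m-\delta)\Omega_P\pm A\Omega_Q$, and by Lemma \ref{calibration} their comass is at most $1$. Hence $\|\vec P\pm\varepsilon\vec Q\|_{s,g}\geq m-\delta+\varepsilon A$, and \eqref{approximate.corner} follows.
\end{proof}

Note that $\vec P\pm\varepsilon\vec Q=(p_1\pm\varepsilon e)\wedge p_2\wedge\dots\wedge p_d$ is simple.

\subsection{Proof of Theorem \ref{holder}}
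Choose $\eta$ so that, in addition, $6(n+1)\eta<(3\alpha-1)/2$. Suppose that $h\neq0$. By \eqref{second.difference} and homogeneity, the left-hand side of \eqref{approximate.corner} is at most $C\Lambda\varepsilon^{1+\alpha}$. Taking $\varepsilon=4\delta/A$ gives $A^{1+\alpha}\leq C\Lambda\delta^\alpha$. Using \eqref{A.bound} and $\delta=CL^{4n+4}\kappa^2$, we deduce
$$1\leq C\Lambda\,\kappa^{(3\alpha-1)/2}L^{6(n+1)}.$$
The right-hand side is a constant times a positive power of $\kappa$, so this is impossible if $\mathcal U$ is small. Hence $h=0$. \qed

\subsection{Proof of Theorem \ref{stability}}
Write $\Delta=\Delta_d(g)$, which we may assume is at most $1$. Choose $\eta$ so that, in addition, $(1-n\eta)/(1+(2n+2)\eta)\geq\beta$.

Suppose first that $h\neq0$. On simple vectors, $\|\tau\|_{s,g}$ differs from $|\tau|_{g_0}$ by at most $\Delta|\tau|_{g_0}$. So for $\varepsilon\leq1$ the left-hand side of \eqref{approximate.corner} is at most $C\varepsilon^2+C\Delta$. Taking $\varepsilon=cA$ with $c$ small yields $A^2\leq C(\delta+\Delta)$. The ratio $\delta/A^2\leq C\kappa L^{6n+6}$ is small, and therefore
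$$\kappa^{1+(2n+2)\eta}\leq CA^2\leq C\Delta.$$
By \eqref{tail}, $|h|_{C^0}\leq C\kappa^{1-n\eta}\leq C\Delta^\beta$. This bound is trivially true if $h=0$.

The stable norms of $g$ and $g_1$ differ by a factor $1+O(|h|_{C^0})$. Hence $\big||\tau|_{g_1}-1\big|\leq C\Delta^\beta$ for every $g_0$-unit simple $\tau$. If $\tau$ spans the plane $P'$, then
$$|\tau|_{g_1}-1=\tfrac12\tr_{P'}(g_1-g_0)+O(|g_1-g_0|^2),$$
with the trace taken using $g_0$. As in Lemma \ref{plane}, some $P'$ has $|\tr_{P'}(g_1-g_0)|\geq c|g_1-g_0|$. Since $|g_1-g_0|$ is small, we conclude that $|g_1-g_0|\leq C\Delta^\beta$. \qed

\section{Proof of Theorem \ref{differentiable}}

The stable norm of a flat metric on $H_1$ comes from an inner product, so it is differentiable away from the origin. For the converse we use Section \ref{setup} with $d=1$ and $\eta=1/(12n)$. We assume that $h\neq0$ and find a point where the norm is not differentiable.

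\subsection{Basic idea}
The error $\delta$ in \eqref{approximate.corner} could round off the corner. To avoid this we start from an optimal $1$-Lipschitz function and modify it only in a slab where $U>2\delta$. There the calibrations of Lemma \ref{calibration} have room to spare, so the modified function is still exactly $1$-Lipschitz.

\subsection{Preliminaries}
Write $p=p_1$. In the present case
$$\Omega^\lambda=du_\lambda,\quad\text{where }u_\lambda=\lambda\,p\cdot x+p\cdot b,\qquad\text{and}\qquad\Omega_Q=dz/|\xi_0|.$$
Let $\mathcal C\subset H^1(T^n,\R)$ be the unit ball of the dual norm, and let $\lambda$ be the largest number with $\lambda p\in\mathcal C$. Lemma \ref{calibration} with $s=0$ gives $\lambda\geq m-\delta$. Proposition \ref{corner} gives $\lambda\leq\|p\|_{s,g}\leq m+\delta$.

Choose $u$ of slope $\lambda p$ with $|du|_g\leq1$ almost everywhere. Then $f=u-u_\lambda$ is a Lipschitz function on $T^n$.

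\begin{lemm}\label{oscillation}
There is $\omega=CL\sqrt\delta$ such that, for every arc $J\subset\R/\Z$ on which $U\leq2\delta$, the oscillation of $f$ on $\{z\in J\}$ is at most $\omega$.
\end{lemm}

\begin{proof}
Lift two points of $\{z\in J\}$ to points $x,y$ in the same slab of $\R^n$. This slab is parallel to $H$ and has width at most $C$. The lattice $H\cap\Z^n$ contains $n-1$ independent vectors of length at most $CL$. Set $T=L/\sqrt\delta$. Since $p\in H$, we may translate $y$ by this lattice so that $|y-x-Tp|\leq CL$.

The segment from $x$ to $y$ stays in the slab and has length at most $CT$. Its unit tangent $\tau$ satisfies $|\tau-p|\leq C\sqrt\delta$. By \eqref{two.sided}, $|\tau|_g-du_\lambda(\tau)\leq C\delta$ along it. Since $u$ is $1$-Lipschitz for $g$, integration gives $f(y)-f(x)\leq C\delta T=CL\sqrt\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{differentiable}}
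By \eqref{A.bound} we have $A\geq2\sqrt{2\delta}$ when $\kappa$ is small. So $\{U>2\delta\}$ is nonempty, and it is not the whole circle because $\min U=0$. As $U$ is a trigonometric polynomial of degree at most $CL$, this set consists of open arcs $I_1,\dots,I_N$ with $N\leq CL$. Label the complementary closed arcs cyclically, so that $I_i$ runs from $J_i$ to $J_{i+1}$. Let $f_i$ be the value of $f$ at some point of $\{z\in J_i\}$, and set
$$A_i=\frac1{|\xi_0|}\int_{I_i}\sqrt{U-2\delta}\,dz.$$
Then $\sum_iA_i\geq(A-\sqrt{2\delta})/L\geq A/(2L)$, while $\sum_i(f_{i+1}-f_i)=0$. So for some $i$,
\begin{equation}\label{room}
A_i-(f_{i+1}-f_i)\geq cA/L^2\geq c\kappa^{1/2}L^{-n-3}\geq3\omega.
\end{equation}
The last inequality holds for small $\kappa$, because $\omega\leq CL^{2n+3}\kappa$ and $(3n+6)\eta<1/2$.

Lift $\overline{I_i}$ to an interval $[z_-,z_+]\subset\R$ and define on it
$$\psi(z)=\frac1{|\xi_0|}\int_{z_-}^z\sqrt{U(t)-2\delta}\,dt.$$
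Since $m-\lambda-\delta\geq-2\delta$, Lemma \ref{calibration} gives $|d(u_\lambda+\psi)|_g\leq1$ on the slab $\{z_-\leq z\leq z_+\}$. On this slab set
$$\tilde f=\min\big\{f+\omega,\ \max\{f,\ f_i-\omega+\psi\}\big\}.$$
Almost everywhere, $d(u_\lambda+\tilde f)$ equals either $du$ or $d(u_\lambda+\psi)$, so its $g$-norm is at most $1$.

On $\{z=z_-\}$, Lemma \ref{oscillation} gives $f\geq f_i-\omega$, and so $\tilde f=f$. On $\{z=z_+\}$, Lemma \ref{oscillation} and \eqref{room} give
$$f_i-\omega+\psi=f_i-\omega+A_i\geq f_{i+1}+2\omega\geq f+\omega,$$
and so $\tilde f=f+\omega$.

Extend $\tilde f$ by $f+\omega$ on $\{z_+\leq z\leq z_-+1\}$. The result is invariant under $H\cap\Z^n$, and it extends to a Lipschitz function on $\R^n$ with $\tilde f(x+\ell)=\tilde f(x)+\omega\xi_0(\ell)$ for all $\ell\in\Z^n$. Then $u_\lambda+\tilde f$ has slope $\lambda p+\omega\xi_0$, and its differential has $g$-norm at most $1$ almost everywhere. Thus $\lambda p+\omega\xi_0\in\mathcal C$. The same argument with $-\xi_0$ in place of $\xi_0$ gives $\lambda p-\omega\xi_0\in\mathcal C$.

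Since $\lambda p\in\partial\mathcal C$, there is $v\neq0$ with $\lambda p\cdot v=\|v\|_{s,g}$. The two inequalities $(\lambda p\pm\omega\xi_0)\cdot v\leq\|v\|_{s,g}$ must then be equalities. So the stable norm has two distinct supporting functionals at $v$, and it is not differentiable there. \qed

\end{document}
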